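\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{\Gamma}
\newcommand{\cA}{{\mathbf A}}
\newcommand{\cB}{{\mathbf B}}
\newcommand{\qn}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{Distance-regular graphs of $q$-Racah type:\\
large diameter and the thin condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $\G$ denote a distance-regular graph of $q$-Racah type with diameter $D\ge3$, and let $T$ denote its subconstituent algebra with respect to a vertex. Terwilliger and \v{Z}itnik obtained a homomorphism from the universal Askey-Wilson algebra onto $T$, under the hypothesis that the irreducible $T$-modules are thin. We show that if $D\ge24$ then $\G$ is a cycle, so that the hypothesis holds automatically. More generally, we show that a $Q$-polynomial distance-regular graph with $D\ge24$, valency at least $3$, and $q^4\ne1$ has classical parameters. For every $D$ we show that the thin hypothesis is necessary for the homomorphism to exist, and we give an example with $D=3$ in which it fails.
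\end{abstract}

%======================================================================
\section{Introduction}

The universal Askey-Wilson algebra $\Delta_q$ is due to Terwilliger \cite{UAW}. Terwilliger and \v{Z}itnik \cite{TZ} connected it to the distance-regular graphs of $q$-Racah type, under a hypothesis called the thin condition. In this paper we examine that hypothesis, and we classify the graphs of $q$-Racah type that have diameter at least $24$.

We begin with the algebra. For nonzero $q\in\C$ with $q^4\ne1$, the associative unital $\C$-algebra $\Delta_q$ has generators $A,B,C$, subject to the centrality of the three elements
\begin{equation}\label{eq:central}
A+\frac{qBC-q^{-1}CB}{q^2-q^{-2}},\qquad
B+\frac{qCA-q^{-1}AC}{q^2-q^{-2}},\qquad
C+\frac{qAB-q^{-1}BA}{q^2-q^{-2}}.
\end{equation}

We turn to the graphs; the definitions are in Section 3. Let $\G$ denote a $Q$-polynomial distance-regular graph with diameter $D\ge3$, valency $k$, eigenvalues $\{\theta_i\}_{i=0}^D$, and dual eigenvalues $\{\theta^*_i\}_{i=0}^D$. Define $\beta$ by $\beta+1=(\theta_0-\theta_3)/(\theta_1-\theta_2)$. If $\beta\ne\pm2$, then we may write $\beta=q^2+q^{-2}$ with $q^4\ne1$, and there are scalars such that
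\begin{equation}\label{eq:eig}
\theta_i=w+uq^{2i-D}+vq^{D-2i},\qquad
\theta^*_i=w^*+u^*q^{2i-D}+v^*q^{D-2i}
\end{equation}
for $0\le i\le D$. We say that $\G$ has {\em $q$-Racah type} when $uvu^*v^*\ne0$. In this case choose $a,b\in\C$ with $a^2=u/v$ and $b^2=u^*/v^*$. Let $T$ denote the subconstituent algebra of $\G$ with respect to a vertex. It is generated by the adjacency matrix $A$ and the dual adjacency matrix $A^*$, and hence by
\[
\cA=\frac{A-wI}{av},\qquad \cB=\frac{A^*-w^*I}{bv^*}.
\]
The main theorem of \cite{TZ} states that if all the irreducible $T$-modules are thin, then there is a surjective homomorphism $\Delta_q\to T$ that sends the generators $A,B$ to $\cA,\cB$.

Our main result is that {\em a distance-regular graph of $q$-Racah type with $D\ge24$ is a cycle}. In this range the theorem of \cite{TZ} therefore holds without the thin hypothesis. The proof uses only $u^*v^*\ne0$. It shows that {\em every $Q$-polynomial distance-regular graph with $D\ge24$, $k\ge3$, and $\beta\ne\pm2$ has classical parameters}. We also show, for all $D\ge3$, that the homomorphism exists only if the irreducible $T$-modules are thin, and that it does not exist for the Moscow-Soicher graph, which has $q$-Racah type and $D=3$.

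The main result belongs to the program of Bannai and Ito \cite{BI} to classify the $Q$-polynomial distance-regular graphs of large diameter. For large $D$ the graphs with $\beta=\pm2$ are known; see \cite[Section 5]{DKT} and \cite{GK}. For $\beta\ne\pm2$, Leonard \cite{Leo} suggested that in large diameter the cycles are the only graphs whose parameters are not polynomials in a power of $q$, and he gave evidence for this. To our knowledge, the earlier proofs of such a statement all assume additional structure. Caughman \cite{C04} treated the bipartite graphs with $D\ge12$, and Miklavi\v{c} \cite{Mik} extended this to $D\ge9$. Lang and Terwilliger \cite{LT} treated the almost-bipartite graphs. In these special cases the known diameter bounds are better than ours. Bannai and Ito also conjectured that $q^2$ is real when $D$ is large; see \cite{C02}, where the bipartite case is settled. Our result gives this for $D\ge24$ and $k\ge3$.

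We do not expect the number $24$ to be optimal. There is a graph of $q$-Racah type with $D=5$ that is not a cycle, and the range $6\le D\le23$ is left open.

The proof compares two estimates for the intersection number $c_3$. The integrality of the eigenvalues of the distance matrices shows that $q^2$ is real, and that the first few differences $\theta^*_i-\theta^*_{i+1}$ are very close to a geometric progression. Terwilliger's balanced set condition \cite{T95} then forces $c_3$ to be large. On the other hand, a theorem of Terwilliger about small multiplicities \cite[Theorem 4.4.4]{BCN} leads to an upper bound on $c_3$. The idea of playing integrality against the smallness of $u^*/v^*$ appears in Caughman's work on the bipartite case \cite{C04}.

Here is the plan of the paper. Sections 2 and 3 contain background on Leonard systems and distance-regular graphs. In Section 4 we study the eigenvalues of the distance matrices. Sections 5 and 6 give the upper and lower bounds on $c_3$. The main results are in Section 7, and the Moscow-Soicher graph is discussed in Section 8.

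%======================================================================
\section{Leonard systems}

In this section we collect the formulas about Leonard systems that we will use.

A {\em Leonard system} of diameter $d$ consists of two linear maps $A,A^*$ on a $(d+1)$-dimensional complex vector space, with distinct eigenvalues $\{\theta_i\}_{i=0}^d$ and $\{\theta^*_i\}_{i=0}^d$ respectively, such that each map is irreducible tridiagonal with respect to an ordered eigenbasis of the other \cite[Definition 1.4]{T01}. The eigenbasis of $A^*$ can be scaled so that the matrix of $A$ has constant row sum $\theta_0$. Let $c_i,a_i,b_i$ denote the subdiagonal, diagonal, and superdiagonal entries in row $i$ of this matrix.

\begin{lemma}\label{lem:LS}
For a Leonard system with $d\ge1$ the following hold.
\begin{itemize}
\item[\rm(i)] {\rm\cite[Theorem 1.9]{T01}.} The ratios
\[
\frac{\theta_{i-2}-\theta_{i+1}}{\theta_{i-1}-\theta_i},\qquad
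\frac{\theta^*_{i-2}-\theta^*_{i+1}}{\theta^*_{i-1}-\theta^*_i}\qquad(2\le i\le d-1)
\]
have a common value, denoted by $\beta+1$.
\item[\rm(ii)] {\rm\cite[Theorem 1.9]{T01}, \cite[Section 19]{T21}.} For $1\le i\le d$ the scalar
\begin{equation}\label{eq:phi}
\phi_i=b_0(\theta^*_1-\theta^*_0)\sum_{h=0}^{i-1}\frac{\theta_h-\theta_{d-h}}{\theta_0-\theta_d}
+(\theta^*_i-\theta^*_0)(\theta_{d-i+1}-\theta_0)
\end{equation}
is nonzero, and
\begin{equation}\label{eq:ciLS}
c_i=\phi_i\,\frac{\prod_{j=i+1}^d(\theta^*_i-\theta^*_j)}{\prod_{j=i}^d(\theta^*_{i-1}-\theta^*_j)}.
\end{equation}
\item[\rm(iii)] {\rm\cite[Theorem 5.3]{TV}.} There are a scalar $\theta^*_{-1}$ and a polynomial of degree at most $2$ whose value at $\theta^*_i$ is $a_i(\theta^*_i-\theta^*_{i-1})(\theta^*_i-\theta^*_{i+1})$ for $0\le i\le d-1$.
\end{itemize}
\end{lemma}

%======================================================================
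\section{Background on distance-regular graphs}

In this section we fix our notation and recall some known results. General references are \cite{BCN,DKT,Talg}.

Let $\G$ denote a distance-regular graph with vertex set $X$, distance function $\partial$, and diameter $D\ge3$. Write $\G_i(y)=\{z\in X\mid\partial(y,z)=i\}$. For $\partial(y,z)=i$, the numbers of neighbors of $y$ in $\G_{i-1}(z)$, $\G_i(z)$, $\G_{i+1}(z)$ are denoted by $c_i,a_i,b_i$. Their sum is the valency $k$. We have $1=c_1\le c_2\le\cdots\le c_D$ and $c_2\le b_1$. Moreover
\begin{equation}\label{eq:3b1}
k\le3b_1.
\end{equation}
Indeed, let $y,z$ be nonadjacent neighbors of a vertex. Among the neighbors of that vertex, $b_1$ lie in $\G_2(y)$, another $b_1$ lie in $\G_2(z)$, and the rest are adjacent to both $y$ and $z$.

Let $\{A_i\}_{i=0}^D$ denote the distance matrices, and put $A=A_1$. They span the Bose-Mesner algebra $M$. Let $\{E_i\}_{i=0}^D$ denote the primitive idempotents of $M$, with $AE_i=\theta_iE_i$ and $\theta_0=k$. From now on we assume that this ordering is {\em $Q$-polynomial}. This means that each $E_i$ is a polynomial of degree $i$ in $E_1$, with respect to the entrywise product. Write $E_1=|X|^{-1}\sum_i\theta^*_iA_i$. The dual eigenvalues $\theta^*_i$ are real and distinct, and the largest of them is $\theta^*_0$, which is the rank $m$ of $E_1$. For the standard basis vectors $\hat y,\hat z$ of $V=\C^X$ we have $|X|\langle E_1\hat y,E_1\hat z\rangle=\theta^*_{\partial(y,z)}$. Put
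\[
\delta_i=\theta^*_i-\theta^*_{i+1}\quad(0\le i\le D-1),\qquad\lambda=\delta_0/\delta_1.
\]
The recurrence $c_i\theta^*_{i-1}+a_i\theta^*_i+b_i\theta^*_{i+1}=\theta_1\theta^*_i$ at $i=0,1$ gives
\begin{equation}\label{eq:b1}
\theta^*_1=m\theta_1/k,\qquad b_1=\lambda(\theta_1+1).
\end{equation}

Fix a vertex. Let $E^*_i$ denote the coordinate projection of $V$ onto the vertices at distance $i$ from it, and put $A^*=\sum_i\theta^*_iE^*_i$. The {\em subconstituent algebra} $T$ is generated by $A,A^*$. The space $V$ is an orthogonal direct sum of irreducible $T$-modules. An irreducible $T$-module $W$ is {\em thin} when $\dim E^*_iW\le1$ for all $i$. This holds if and only if $\dim E_iW\le1$ for all $i$ \cite[Lemmas 3.9, 3.12]{Talg}. On a thin irreducible module $A,A^*$ act as a Leonard system, whose two eigenvalue sequences are runs of consecutive terms of $\{\theta_i\}$ and $\{\theta^*_i\}$ \cite[Theorem 4.1]{Talg2}.

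The irreducible module containing the all-ones vector is called {\em primary}. It is thin with diameter $D$, and its parameters $c_i,a_i,b_i$ are those of $\G$. So Lemma \ref{lem:LS} applies to $\G$. Part (i) gives (\ref{eq:eig}) when $\beta\ne\pm2$, and it gives
\begin{equation}\label{eq:rec}
\delta_{i-1}+\delta_{i+1}=\beta\delta_i\qquad(1\le i\le D-2).
\end{equation}
By part (iii) and $a_0=0$, there is a polynomial $\ell$ of degree at most $1$ such that
\begin{equation}\label{eq:ell}
\ell(\theta^*_i)=\frac{a_i\delta_{i-1}\delta_i}{\theta^*_0-\theta^*_i}\qquad(1\le i\le D-1).
\end{equation}

The next three lemmas are known.

\begin{lemma}\label{lem:int}
Assume that $D\ge5$ and $k\ge3$. Then the eigenvalues of each $A_i$ are integers, and $\beta$ and the $\theta^*_i$ are rational.
\end{lemma}

\begin{proof}
A Galois automorphism sends a $Q$-polynomial ordering to a $Q$-polynomial ordering. So if the ordering is unique, then the $E_i$ are rational. Otherwise, by a theorem of Dickie \cite{Dickie} (see also \cite{MK}), $\G$ is a hypercube, a halved cube, a folded cube, or a dual polar graph of type ${}^2A_{2D-1}$. These graphs have integral eigenvalues, so again the $E_i$ are rational. The assertions follow.
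\end{proof}

\begin{lemma}{\rm\cite[Theorem 4.4.4]{BCN}.}\label{lem:mk}
If $m<k$, then $\lambda$ is an algebraic integer.
\end{lemma}

\begin{proof}
Let $A'$ denote the adjacency matrix of the graph induced on $\G_1(y)$. The $k$ vectors $E_1\hat z$ with $z\in\G_1(y)$ lie in an affine hyperplane of $E_1V$, so they are affinely dependent. Their Gram matrix is proportional to $(\delta_0+\delta_1)I+\delta_1A'+\theta^*_2J$, where $J$ is the all-ones matrix. Hence $-1-\lambda$ is an eigenvalue of $A'$.
\end{proof}

\begin{lemma}{\rm\cite[Theorem 3.3]{T95}.}\label{lem:bal}
Let $\partial(y,z)=3$, and put $Y=\G_1(y)\cap\G_2(z)$ and $Z=\G_2(y)\cap\G_1(z)$. Then
\[
\sum_{y'\in Y}E_1\hat y'-\sum_{z'\in Z}E_1\hat z'
=c_3\,\frac{\theta^*_1-\theta^*_2}{\theta^*_0-\theta^*_3}\,(E_1\hat y-E_1\hat z)
=\frac{c_3}{\beta+1}(E_1\hat y-E_1\hat z).
\]
\end{lemma}

%======================================================================
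\section{The eigenvalues of the distance matrices}

Throughout Sections 4--6 we make the following assumption. In Section 7 we will see that it is contradictory.

\begin{assumption}\label{ass}
We have $D\ge24$, $k\ge3$, $\beta\ne\pm2$, and $u^*v^*\ne0$ in (\ref{eq:eig}).
\end{assumption}

Replacing $q$ by $q^{-1}$ interchanges $u,v$ and interchanges $u^*,v^*$. So we may assume that $|q|\ge1$. Define
\[
t=q^2,\qquad\tau=|t|,\qquad\zeta=\frac{u^*}{v^*},\qquad f_r=1-\zeta t^r,\qquad[i]=\frac{t^i-1}{t-1}.
\]
Let $n\ge1$ denote the denominator of the rational number $\beta=t+t^{-1}$. By (\ref{eq:eig}),
\begin{equation}\label{eq:diff}
\theta^*_i-\theta^*_j=v^*q^D(t^{-i}-t^{-j})f_{i+j-D}.
\end{equation}
Hence $t^i\ne1$ for $1\le i\le D$, and $f_r\ne0$ for $|r|\le D-1$. We have $\lambda=tf_{1-D}/f_{3-D}$, and therefore
\begin{equation}\label{eq:Theta}
\Theta:=\lambda^2-\beta\lambda+1=\frac{\zeta t^{3-D}(t-t^{-1})^2}{f_{3-D}^2}\ne0.
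\end{equation}
Since $\lambda$ is rational, $\Theta\in\Q$ and $\zeta\in\Q(t)$.

Let $\nu_i$ denote the eigenvalue of $A_i$ on $E_DV$. It is an integer by Lemma \ref{lem:int}. In the formulas below, a factor $f_D$ that occurs in both the numerator and the denominator is to be cancelled.

\begin{lemma}\label{lem:nu}
For $1\le i\le D$,
\begin{equation}\label{eq:nu}
\nu_i=(-1)^it^{\binom i2}\,\frac{[D][D-1]\cdots[D-i+1]}{[1][2]\cdots[i]}\,
\frac{f_{2i-D}\prod_{r=1}^{i-1}f_{r-D}}{\prod_{r=1}^if_r}.
\end{equation}
In particular,
\begin{equation}\label{eq:thD}
\theta_D=-[D]\frac{f_{2-D}}{f_1},\qquad\theta_D+1=-t[D-1]\frac{f_{1-D}}{f_1}.
\end{equation}
Moreover,
\begin{equation}\label{eq:dual}
(\theta_D+1)\frac{\theta^*_1-\theta^*_D}{\theta^*_0-\theta^*_1}
=-t^{2-D}[D-1]^2
=(\theta^*_D+1)\frac{\theta_1-\theta_D}{\theta_0-\theta_1}.
\end{equation}
\end{lemma}

\begin{proof}
For $0\le j<D$, the $j$-th entrywise power of $E_1$ is annihilated by $E_D$. So $\sum_i\nu_i\theta_i^{*j}=0$. Since $\nu_0=1$, this Vandermonde system gives
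\[
\nu_i=\frac{\prod_{j\ne0}(\theta^*_0-\theta^*_j)}{\prod_{j\ne i}(\theta^*_i-\theta^*_j)}.
\]
Evaluating this with (\ref{eq:diff}) yields (\ref{eq:nu}). The case $i=1$ gives (\ref{eq:thD}), and then the first equation in (\ref{eq:dual}).

Next let $\nu^*_i=|X|(E_i)_{yz}$, where $\partial(y,z)=D$. Then $\nu^*_0=1$ and $\nu^*_1=\theta^*_D$. For $0\le j<D$ we have $\sum_i\nu^*_i\theta_i^j=|X|(A^j)_{yz}=0$. The same calculation, with $f_r$ replaced by $v-ut^r$, gives the second equation in (\ref{eq:dual}).
\end{proof}

\begin{lemma}\label{lem:padic}
For $2\le i\le D$ the integer $\nu_i$ is divisible by $n^{\binom i2-1}$. For every prime $p$ dividing $n$ we have $|n\Theta|_p\le1$.
\end{lemma}

\begin{proof}
Let $p$ divide $n$, and extend the $p$-adic absolute value to $\Q(t)$. Put $P=|\beta|_p=|n|_p^{-1}>1$. The assertions are unaffected by the substitution $(t,\zeta)\mapsto(t^{-1},\zeta^{-1})$, so in this proof we may assume that $|t|_p=P$.

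Since $\theta_D$ is an integer, (\ref{eq:thD}) gives $|f_1|_p\ge P^{D-1}|f_{2-D}|_p$. This fails if $|\zeta|_p<P^{D-2}$. So $|\zeta|_p\ge P^{D-2}$. Consequently $|f_r|_p=|\zeta|_pP^r$ for $r\ge3-D$, while $|f_{2-D}|_p$ and $|f_{1-D}|_p$ are at most $|\zeta|_pP^{2-D}$. Now (\ref{eq:nu}) shows that $|\nu_i|_p\le P^N$, where
\[
N=\binom i2+i(D-i)+(2i-D)+1+\sum_{r=1}^{i-1}(r-D)-\binom{i+1}2=1-\binom i2.
\]
Also $|\Theta|_p=P^{D-1}/|\zeta|_p\le P$ by (\ref{eq:Theta}).
\end{proof}

We would like to compare the divisibility of $\nu_D$ with its size. One of the denominators in (\ref{eq:nu}) may be very small, and we now remove it. Put $\qn i=(q^i-q^{-i})/(q-q^{-1})$ and $h_r=q^{-r}f_r=q^{-r}-\zeta q^r$. Define
\[
U=\frac{\prod_{r=2}^{D-1}h_{-r}}{\prod_{r=1}^{D-1}h_r},\qquad
W_j=\qn D\qn{D-1}h_jU\quad(1\le j\le D-1).
\]

\begin{lemma}\label{lem:W}
Put $E=(D^2-4D+1)/2$. Then $|W_j|\ge n^E$ for $1\le j\le D-1$.
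\end{lemma}

\begin{proof}
By (\ref{eq:nu}) we have $(-1)^D\nu_D=h_{-1}U$ and $(-1)^{D-1}\nu_{D-1}=\qn Dh_{D-2}U$. One checks that $\qn{D-1}h_j=\qn{j+1}h_{D-2}+\qn{D-2-j}h_{-1}$. Therefore
\[
(-1)^{D-1}W_j=\qn{j+1}\nu_{D-1}-\qn D\qn{D-2-j}\nu_D.
\]
The coefficients of $\nu_{D-1}$ and $\nu_D$ are integer polynomials in $\gamma=q+q^{-1}$, of degree at most $D-1$ and $2D-5$ respectively. Every exponent that occurs in them has the parity of $j$. Since $\gamma^2=\beta+2$, we see that $W_j^2\in\Q$ and that $n^{1/2}\gamma$ is an algebraic integer. Observe that
\[
E=\binom{D-1}2-1-\frac{D-1}2=\binom D2-1-\frac{3(D-1)}2.
\]
So $n^{-E}W_j$ is an algebraic integer by Lemma \ref{lem:padic}. Its square is rational and nonzero, and the result follows.
\end{proof}

\begin{lemma}\label{lem:real}
The scalars $t,\zeta$ are real. Moreover $\tau\ge2$ and $|\zeta|\le1$.
\end{lemma}

\begin{proof}
View $U$ as a rational function of $\zeta$. Its partial fraction expansion is $U=\sum_{i=1}^{D-1}K_i/h_i$, where
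\[
K_i=\frac{\prod_{r=2}^{D-1}\qn{i+r}}{\prod_{1\le r\le D-1,\;r\ne i}\qn{i-r}}
=\pm\frac{\qn{D-1+i}!}{\qn{i+1}!\,\qn{i-1}!\,\qn{D-1-i}!}
\]
and $\qn r!=\qn1\qn2\cdots\qn r$. Up to sign this is a Gaussian multinomial coefficient. As such it is a Laurent polynomial in $q$ of degree $i(2D-2-i)-1\le D^2-2D$, whose coefficients are nonnegative and have sum at most $3^{D-1+i}$. Also $|\qn D\qn{D-1}|\le D^2|q|^{2D}$. Choose $j$ so that $|h_j|$ is minimal. Then Lemma \ref{lem:W} gives
\begin{equation}\label{eq:small}
n^E\le|\qn D\qn{D-1}|\sum_{i=1}^{D-1}|K_i|\le D^2\,9^D\,\tau^{D^2/2}.
\end{equation}

Suppose that $\tau<2$, so that $|\beta|<5/2$. If $n=1$ then $\beta\in\{0,\pm1\}$. Then $t$ is a root of unity of order at most $6$, which is impossible. If $n=2$ then $|\beta|\le3/2$ and $\tau=1$. So it suffices to refute (\ref{eq:small}) for $(n,\tau)=(2,1)$ and $(3,2)$. At $D=24$ the natural logarithm of the left side exceeds $166$ and $264$ respectively, while that of the right side is below $60$ and $259$. In both cases the difference increases with $D$. Hence $\tau\ge2$.

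Since $t+t^{-1}$ is real and $|t|>1$, the scalar $t$ is real, and so is $\zeta$. By (\ref{eq:nu}),
\[
1\le|\nu_D|=\prod_{r=1}^{D-1}\left|\frac{t^r-\zeta}{1-\zeta t^r}\right|.
\]
We have $(t^r-\zeta)^2-(1-\zeta t^r)^2=(t^{2r}-1)(1-\zeta^2)$. So if $|\zeta|>1$ then every factor is less than $1$, a contradiction.
\end{proof}

Define the real number $s\ge0$ by $|\zeta|=\tau^{-s}$.

\begin{lemma}\label{lem:n}
We have $n\le\tau^{4/3}$ and $n^{D/2-2}\le\tau^{s+1}$.
\end{lemma}

\begin{proof}
We may assume that $n\ge2$. Let $j$ denote an element of $\{1,\ldots,D-1\}$ that is nearest to $s$. For the other elements $r$ of this set,
\[
|f_r|\ge\tau^{\max(r-s,0)}\bigl(1-2^{-|r-s|}\bigr).
\]
On each side of $s$ the successive distances $|r-s|$ are at least $\frac12,\frac32,\ldots$, and $\prod_{i\ge0}(1-2^{-i-1/2})>1/8$. Also $\prod_{r\ge2}|f_{-r}|\le\prod_{r\ge2}(1+2^{-r})<2$ and $|\qn D\qn{D-1}|\le4\tau^{D-3/2}$. Since
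\[
|W_j|=|\qn D\qn{D-1}|\,\tau^{\binom D2-\frac{j+1}2}\,
\frac{\prod_{r=2}^{D-1}|f_{-r}|}{\prod_{r\ne j}|f_r|},
\]
we obtain $|W_j|\le2^9\tau^N\le n^9\tau^N$, where
\[
N=D-2+\frac j2+\sum_{r\ne j}\min(r,s).
\]
By Lemma \ref{lem:W} we have $n^{D^2-4D-17}\le\tau^{2N}$. Using $\min(r,s)\le r$ we find $2N\le D^2+D-4$. Using $\min(r,s)\le s$ and $j\le s+1$ we find $2N\le(2D-3)(s+1)$. For $D\ge24$,
\[
\frac{D^2+D-4}{D^2-4D-17}\le\frac43,\qquad\frac{D^2-4D-17}{2D-3}\ge\frac D2-2.
\]
The result follows.
\end{proof}

%======================================================================
\section{An upper bound on $c_3$}

We continue to work under Assumption \ref{ass}. By Lemma \ref{lem:real}, the numbers $f_r$ $(r\le9-D)$ and $1-t^{-i}$ $(i\ge D-4)$ are within $2^{-15}$ of $1$. To absorb such factors, we write $\alpha\lesssim\alpha'$ for $\alpha\le1.001\,\alpha'$.

\begin{lemma}\label{lem:mgek}
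We have $m\ge k$.
\end{lemma}

\begin{proof}
Otherwise $\lambda\in\Z$ by Lemma \ref{lem:mk}, so $n\Theta$ is a nonzero integer. But $|n\Theta|\lesssim\tau^{4/3}\tau^{5-D}$ by (\ref{eq:Theta}) and Lemma \ref{lem:n}, so $|n\Theta|<1$.
\end{proof}

\begin{lemma}\label{lem:rho}
For $1\le i\le D$ we have $c_i=\omega_i\rho_i$, where
\[
\omega_i=[i]\,t^{i-1}\,\frac{f_{1-D}f_{2-D}\,f_i}{f_1\,f_{2i-1-D}f_{2i-D}}
\]
and the sequence $\rho_i$ is a linear combination of $1,t^i,t^{-i}$ with $\rho_1=1$. If $|\theta_D+1|\le|\theta_1+1|$, then $0<\rho_D\le1$.
\end{lemma}

\begin{proof}
The sum in (\ref{eq:phi}) is a constant multiple of $(1-t^{-i})(1-t^{i-D-1})$. The last term in (\ref{eq:phi}) is a constant multiple of $(1-t^{-i})(1-t^{i-D-1})f_{i-D}(v-ut^{1-i})$. Hence
\[
\phi_i=(1-t^{-i})(1-t^{i-D-1})\pi_i,
\]
where $\pi_i$ is a linear combination of $1,t^i,t^{-i}$. Put $\rho_i=\pi_i/\pi_1$, and evaluate (\ref{eq:ciLS}) using (\ref{eq:diff}). This shows that $c_i$ is a constant multiple of $\omega_i\rho_i$. The constant is $1$, since $c_1=\omega_1=1$.

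Put $\mu=m/k$. By (\ref{eq:b1}) we have $\theta^*_1=\mu\theta_1$ and $\theta^*_0-\theta^*_1=\mu(\theta_0-\theta_1)$. Now (\ref{eq:phi}) gives $\phi_1=\mu(\theta_1-\theta_0)\theta_D$ and $\phi_D=(\theta_1-\theta_0)\theta^*_D$. Since $\rho_D=\phi_D/\phi_1$, we get $\theta^*_D=\mu\rho_D\theta_D$. So (\ref{eq:dual}) becomes
\[
(\theta_D+1)(\theta_1-\rho_D\theta_D)=(\mu\rho_D\theta_D+1)(\theta_1-\theta_D).
\]
We have $\theta_D\ne0$ by (\ref{eq:thD}) and $\theta_1+1\ne0$ by (\ref{eq:b1}). So this equation rearranges to
\[
\frac1{\rho_D}=1+(\mu-1)\left(1-\frac{\theta_D+1}{\theta_1+1}\right).
\]
The last assertion follows, because $\mu\ge1$ by Lemma \ref{lem:mgek}.
\end{proof}

\begin{lemma}\label{lem:upper}
At least one of the following holds:
\[
{\rm(I)}\quad c_3\le8\tau^3|f_3/f_1|;\qquad\qquad
{\rm(II)}\quad|\zeta|^{1/2}c_3\le128\,\tau^{(21-D)/2}.
\]
\end{lemma}

\begin{proof}
Note that $|[3]|\le\frac74\tau^2$. First assume that $|\theta_D+1|>|\theta_1+1|$. By (\ref{eq:3b1}), (\ref{eq:b1}), (\ref{eq:thD}),
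\[
k\le3|\lambda||\theta_D+1|\lesssim3\tau|\theta_D|.
\]
The equation $AA_2=b_1A_1+a_2A_2+c_3A_3$ gives $c_3\nu_3=(\theta_D-a_2)\nu_2-b_1\nu_1$. By (\ref{eq:nu}) we have $|\nu_1/\nu_2|<10^{-5}$ and $|\theta_D\nu_2/\nu_3|\lesssim|[3]f_3/f_1|$. Therefore
\[
c_3\lesssim(3\tau+1)\,|[3]f_3/f_1|\le\tfrac{49}8\tau^3|f_3/f_1|,
\]
and (I) holds.

For the rest of the proof assume that $|\theta_D+1|\le|\theta_1+1|$, so that $0<\rho_D\le1$. Since $\rho_1=1$ we can write
\[
\rho_i=t^{1-i}+(1-t^{1-i})\sigma_i,
\]
where $\sigma_i$ is a polynomial of degree at most $1$ in $t^i$. Then
\begin{equation}\label{eq:c3}
c_3\lesssim\tfrac74\tau^2|f_3/f_1|\,S,\qquad\mbox{where }S=1+(\tau^2-1)|\sigma_3|.
\end{equation}
Any two of the $\sigma_i$ determine the others by linear interpolation. Using $|\sigma_D|\lesssim1$, we obtain
\begin{align}
(\tau-1)|\sigma_3|&\lesssim\tau|\rho_{D-1}|+1,\label{eq:i1}\\
(\tau^2-1)|\sigma_3|&\lesssim\tau^2|\rho_{D-2}|+1,\label{eq:i2}\\
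|\rho_{D-1}|&\lesssim2|\rho_{D-2}|+1.\label{eq:i3}
\end{align}
Put $F=|f_{D-1}|$. We have $tf_{D-2}=f_{D-1}+t-1$ and $t^2f_{D-3}=f_{D-1}+t^2-1$. So the inequality $c_{D-1}\le c_D$ gives
\begin{equation}\label{eq:i4}
\tau|\rho_{D-1}|\lesssim\tau^3\,\frac{|f_{D-2}f_{D-3}|}{F^2}
\le\Bigl(1+\frac{\tau+1}F\Bigr)\Bigl(1+\frac{\tau^2}F\Bigr).
\end{equation}

{\em Case $F\ge\tau^4$.} The right side of (\ref{eq:i4}) is less than $1.49$. By (\ref{eq:i1}) we have $S\le1+2.5(\tau+1)\le4.25\tau$, and (I) follows from (\ref{eq:c3}).

{\em Case $1/10\le F<\tau^4$.} Here $|\zeta|\le\frac{17}{16}\tau^{5-D}$, so $|f_3/f_1|\lesssim1$. The right side of (\ref{eq:i4}) is at most $(10\tau+11)(10\tau^2+1)$. By (\ref{eq:i1}) we have $S\le240\tau^4$, so $c_3\le421\tau^6$. Hence $|\zeta|^{1/2}c_3\le435\,\tau^{(17-D)/2}$, which implies (II).

{\em Case $F<1/10$.} Here $|\zeta|\le1.1\,\tau^{1-D}$, so $|f_3/f_1|\lesssim1$. Moreover
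\[
|f_{D-2}|\ge0.45,\qquad|f_{D-3}|\ge0.725,\qquad|f_{D-4}f_{D-5}|\le1.216.
\]
The inequalities $c_{D-2}\le c_{D-1}$ and $c_{D-2}\le c_D$ give
\begin{align*}
|\rho_{D-2}|&\lesssim\tau^2F\,\frac{|f_{D-4}f_{D-5}|}{f_{D-2}^2|f_{D-3}|}\,|\rho_{D-1}|\le8.3\,\tau^2F|\rho_{D-1}|,\\
|\rho_{D-2}|&\lesssim\tau^4\,\frac{|f_{D-4}f_{D-5}|}{F|f_{D-2}|}\le2.71\,\tau^4/F.
\end{align*}
Multiplying these and using (\ref{eq:i3}), we find $|\rho_{D-2}|^2\le22.6\,\tau^6(2|\rho_{D-2}|+1)$. So $|\rho_{D-2}|\le46\tau^6$. By (\ref{eq:c3}) and (\ref{eq:i2}) we have $c_3\le81\tau^{10}$, which implies (II).
\end{proof}

%======================================================================
\section{Lower bounds on $c_3$}

We continue to work under Assumption \ref{ass}. In this section we use Lemma \ref{lem:bal} to write $\delta_2/\delta_1$ as a fraction whose denominator is controlled by $c_3$.

\begin{lemma}\label{lem:P}
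There exist rational numbers $P_1,P_2$ such that
\[
P_1\delta_2=P_2\delta_1,\qquad nP_1\in\Z,\qquad n^2P_2\in\Z,\qquad0<|P_1|\le(|\beta|+1)c_3.
\]
\end{lemma}

\begin{proof}
Take $y,z,Y,Z$ as in Lemma \ref{lem:bal}. Put $Y'=\G_1(y)\cap\G_3(z)$ and $\kappa=c_3/(\beta+1)$. For $x\in Y\cup Y'$ define
\[
e=|\G_1(x)\cap Y|,\qquad g=|\G_3(x)\cap Z|.
\]
Take the inner product of the equation in Lemma \ref{lem:bal} with $|X|E_1\hat x$. If $x\in Y$, then $x$ has $c_2$ neighbors in $Z$. The two sums contribute $c_3\theta^*_2+\delta_0+(e+1)\delta_1$ and $c_3\theta^*_2+c_2\delta_1-g\delta_2$, and the right side is $\kappa\delta_1$. If $x\in Y'$, then the sums contribute $c_3\theta^*_2+e\delta_1$ and $c_3\theta^*_2-g\delta_2$, and the right side is $\kappa(\delta_1+\delta_2)$. Using $\delta_0=\beta\delta_1-\delta_2$, we obtain
\begin{align}
(g-1)\delta_2&=(\kappa+c_2-e-\beta-1)\delta_1&&(x\in Y),\label{eq:Y}\\
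(g-\kappa)\delta_2&=(\kappa-e)\delta_1&&(x\in Y').\label{eq:Y'}
\end{align}
Recall that $0\le g\le c_3$. If the left side of one of these equations is nonzero for some $x$, then multiplying that equation by $\beta+1$ gives the required relation.

So assume that $g=1$ for all $x\in Y$, and $g=\kappa$ for all $x\in Y'$. We will obtain a contradiction. For $x\in Y$ we have $c_3\ge c_2+g=c_2+1$, and (\ref{eq:Y}) gives
\begin{equation}\label{eq:deg1}
c_3=(\beta+1)(\beta+1+e-c_2).
\end{equation}
Thus the rational number $\beta$ is an integer. Hence $|\beta|\ge3$ and $\tau>2.6$.

Count the pairs in $\G_1(y)\times Z$ whose entries are at distance $3$. Each vertex of $Z$ occurs in $b_2$ of them. Sorting the first entries by their distance from $z$, we get $c_3b_2=c_3+a_3\kappa+b_3c_3$. Since $b_2-b_3=a_3+c_3-a_2-c_2$, this becomes
\begin{equation}\label{eq:deg2}
\frac\beta{\beta+1}a_3-a_2+(c_3-c_2-1)=0.
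\end{equation}

We claim that the polynomial $\ell$ in (\ref{eq:ell}) is zero. Note that $\delta_0>0$, and that by (\ref{eq:diff}) the ratio $\delta_{i-1}/(t\delta_i)$ is within $10^{-3}$ of $1$ for $1\le i\le4$.

Suppose that $\beta<0$. Then $\kappa<0$, so $Y'$ is empty. Hence $a_3=0$ and $\ell(\theta^*_3)=0$. The numbers $\delta_0,\delta_1,\delta_2$ alternate in sign and decrease in absolute value. Therefore $\theta^*_1<\theta^*_3<\theta^*_2$, while $\ell(\theta^*_1)\le0$ and $\ell(\theta^*_2)\le0$. This forces $\ell=0$.

Suppose that $\beta>0$. Then $\delta_0,\ldots,\delta_4$ are positive, so $\ell(\theta^*_4)\ge0$. Consequently $(\delta_2+\delta_3)\ell(\theta^*_3)\ge\delta_3\ell(\theta^*_2)$, and (\ref{eq:ell}) gives
\[
a_3\ge\frac{\delta_1}{\delta_2+\delta_3}\,a_2\ge1.8\,a_2.
\]
Since $\beta/(\beta+1)\ge3/4$, equation (\ref{eq:deg2}) forces $a_2=a_3=0$. So again $\ell=0$.

By the claim, $a_1=a_2=a_3=0$. So $e=0$ in (\ref{eq:deg1}), and $c_3=c_2+1$ by (\ref{eq:deg2}). Now (\ref{eq:deg1}) reads $(c_2-\beta)(\beta+2)=0$, whence $c_2=\beta\ge3$. But a distance-regular graph with $D\ge4$ and $c_2\ge2$ satisfies $c_3\ge\frac32c_2$ \cite[Theorem 5.4.1]{BCN}. This contradicts $c_3=c_2+1$.
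\end{proof}

\begin{lemma}\label{lem:lower}
We have
\begin{align}
\tau^{(D-7)/2}&\le1.34\,n^{3/2}|\zeta|^{1/2}c_3,\label{eq:L1}\\
\tau^{\lfloor D/2\rfloor-2}&\le\tfrac83\,n^{\lceil D/2\rceil}|f_1|\,c_3.\label{eq:L2}
\end{align}
\end{lemma}

\begin{proof}
Take $P_1,P_2$ from Lemma \ref{lem:P}. Since $\lambda=\beta-P_2/P_1$, we have
\[
\Theta P_1^2=P_2^2-\beta P_1P_2+P_1^2.
\]
The denominator of this number divides a power of $n$. By Lemma \ref{lem:padic} and $nP_1\in\Z$, it follows that $n^3\Theta P_1^2$ is a nonzero integer. So by (\ref{eq:Theta}),
\[
\tau^{(D-3)/2}\lesssim n^{3/2}|\zeta|^{1/2}(\tau-\tau^{-1})(\tau+1+\tau^{-1})\,c_3.
\]
For $\tau\ge2$ we have $(\tau-\tau^{-1})(\tau+1+\tau^{-1})\le\frac43\tau^2$. This gives (\ref{eq:L1}).

By (\ref{eq:rec}) and induction, $n^iP_1\delta_i/\delta_1\in\Z$ for $1\le i\le D-1$. Put $i=\lfloor D/2\rfloor$ and $j=\lceil D/2\rceil+1$. Then $\theta^*_i-\theta^*_j=\delta_i+\cdots+\delta_{j-1}$, so $n^{j-1}P_1(\theta^*_i-\theta^*_j)/\delta_1$ is a nonzero integer. We have $i+j-D=1$ and $j-i\in\{1,2\}$. So by (\ref{eq:diff}),
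\[
|(\theta^*_i-\theta^*_j)/\delta_1|\lesssim\tfrac32\tau^{1-i}|f_1|.
\]
Since $|P_1|\le\frac74\tau c_3$, we obtain (\ref{eq:L2}).
\end{proof}

%======================================================================
\section{The main results}

In this section we compare the bounds on $c_3$, and then we return to the algebra $\Delta_q$.

\begin{theorem}\label{thm:main}
Let $\G$ denote a $Q$-polynomial distance-regular graph with $D\ge24$, $k\ge3$, and $\beta\ne\pm2$. Then $u^*v^*=0$ in {\rm(\ref{eq:eig})}.
\end{theorem}

\begin{proof}
Suppose not, so that Assumption \ref{ass} holds. We rule out both alternatives in Lemma \ref{lem:upper}. Recall that $\tau\ge2$.

Assume (II). By Lemma \ref{lem:n} we have $n^{3/2}\le\tau^2$. So (\ref{eq:L1}) gives $\tau^{D-16}\le172$. But $\tau^{D-16}\ge256$.

Assume (I) and $s\ge2$. Then $|f_3|\le\frac32\tau$ and $|f_1|\ge\frac12$, so $c_3\le24\tau^4$. By Lemma \ref{lem:n} we have $n\le\tau^{(s+1)/10}$, so
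\[
n^{3/2}|\zeta|^{1/2}\le\tau^{0.15-0.35s}\le\tau^{-0.55}.
\]
Now (\ref{eq:L1}) gives $\tau^{5.05}\le32.16$. But $2^{5.05}>33$.

Assume (I) and $s<2$. Then $|f_3|\le\frac32\tau^{3-s}$, so $|f_1|c_3\le12\tau^{6-s}$. Now (\ref{eq:L2}) gives
\[
\tau^{4+s}\le32\,n^{\lceil D/2\rceil}.
\]
If $n=1$, then $|\beta|\ge3$ and $\tau^4>45$, a contradiction. So $n\ge2$. By Lemma \ref{lem:n} we have $\tau^3\ge2^{10}$, so $\tau>10$. Since $\lceil D/2\rceil\le\frac54(D/2-2)$, the same lemma gives $n^{\lceil D/2\rceil}\le\tau^{5(s+1)/4}$. Hence $\tau^{(11-s)/4}\le32$. This is impossible, because the exponent exceeds $2$.
\end{proof}

\begin{theorem}\label{thm:cycle}
A distance-regular graph of $q$-Racah type with diameter $D\ge24$ is a cycle.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:main} the valency is $2$.
\end{proof}

\begin{corollary}
Let $\G$ denote a $Q$-polynomial distance-regular graph with $D\ge24$, $k\ge3$, and $\beta\ne\pm2$. Then $\G$ has classical parameters, and one of $q^2,q^{-2}$ is an integer.
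\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, after replacing $q$ by $q^{-1}$ if necessary, we have $u^*=0$. Then $t=q^2=\delta_0/\delta_1$ is real, and $\theta^*_i-\theta^*_0=(\theta^*_1-\theta^*_0)[i]t^{1-i}$ for $0\le i\le D$. A $Q$-polynomial graph with such dual eigenvalues has classical parameters with base $t$; see \cite[Theorem 4.2]{T95} or \cite[Theorem 8.4.1]{BCN}. The base is an integer by \cite[Proposition 6.2.1]{BCN}.
\end{proof}

Next we show that the hypothesis in \cite{TZ} is necessary. The argument is in the spirit of \cite[Theorem 6.2]{TV}, where $A$ and $A^*$ are assumed to be multiplicity-free.

\begin{theorem}\label{thm:iff}
Assume that $\G$ has $q$-Racah type and $D\ge3$. Then the following are equivalent.
\begin{itemize}
\item[\rm(i)] There is a $\C$-algebra homomorphism $\Delta_q\to T$ that sends $A\mapsto\cA$ and $B\mapsto\cB$.
\item[\rm(ii)] The irreducible $T$-modules are all thin.
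\end{itemize}
A homomorphism as in {\rm(i)} is surjective.
\end{theorem}

\begin{proof}
Surjectivity holds because $\cA,\cB$ generate $T$. The implication (ii)$\Rightarrow$(i) is \cite[Theorem 5.14]{TZ}.

Assume (i), and let $W$ denote an irreducible $T$-module. The elements (\ref{eq:central}) act on $W$ as scalars, by Schur's lemma. Use the third element to eliminate $C$ from the second. This shows that on $W$,
\begin{equation}\label{eq:AW}
\cB\cA^2=\beta\cA\cB\cA-\cA^2\cB-(q^2-q^{-2})^2\cB+\gamma\cA+\gamma'I
\end{equation}
for some $\gamma,\gamma'\in\C$. Let $i$ be minimal with $E^*_iW\ne0$, and let $\xi\in E^*_iW$ denote an eigenvector for $E^*_iAE^*_i$. Then $\cA\xi\in\C\xi+E^*_{i+1}W$. So both $\cB\xi$ and $\cB\cA\xi$ lie in the span of $\xi,\cA\xi$. By (\ref{eq:AW}) and induction, $\cB\cA^j\xi\in M\xi$ for all $j\ge0$. Thus $M\xi$ is a nonzero $T$-module, and it equals $W$. Therefore $E_jW=\C E_j\xi$ for all $j$, and $W$ is thin.
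\end{proof}

\begin{theorem}\label{thm:hom}
Assume that $\G$ has $q$-Racah type and $D\ge24$. Then there is a surjective $\C$-algebra homomorphism $\Delta_q\to T$ that sends $A\mapsto\cA$ and $B\mapsto\cB$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:cycle}, $\G$ is a cycle. The reflection that fixes the base vertex commutes with $T$, and each $E^*_i$ has rank at most $1$ on each of its two eigenspaces. So the irreducible $T$-modules are thin, and Theorem \ref{thm:iff} applies.
\end{proof}

\begin{rem}
The bipartite double of the Higman-Sims graph has intersection array $\{22,21,16,6,1;1,6,16,21,22\}$. It is $2$-homogeneous, and it has $q$-Racah type with $\beta=3$; see \cite[Section 6]{TZ}. So in Theorem \ref{thm:cycle} the number $24$ cannot be replaced by $5$. We expect that it can be replaced by $6$, but we have not proved this. We also do not know whether Theorem \ref{thm:hom} holds for $4\le D\le23$.
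\end{rem}

%======================================================================
\section{The Moscow-Soicher graph}

In this section we show that Theorem \ref{thm:hom} fails for $D=3$. Let $\G$ denote the distance-regular graph with intersection array $\{110,81,12;1,18,90\}$ that is described in \cite{Soi}. Order its eigenvalues as $110,26,2,-10$. Then $\{\theta^*_i\}_{i=0}^3$ is the sequence $55,13,-1,-15$.

\begin{lemma}
The graph $\G$ has $q$-Racah type, with $q^2=2+\sqrt3$.
\end{lemma}

\begin{proof}
The eigenvalues of $A_0,\ldots,A_3$ on $E_3V$ are $1,-10,15,-6$. We have
\[
55^2-10\cdot13^2+15\cdot1^2-6\cdot15^2=0,
\]
so the entrywise square of $E_1$ lies in the span of $E_0,E_1,E_2$. Since the $\theta^*_i$ are distinct, the ordering is $Q$-polynomial. We find $\beta=4$. If one of $u,v,u^*,v^*$ were zero, then $q^2$ would be a ratio of differences of eigenvalues or of dual eigenvalues. This is impossible, since $q^2$ is irrational.
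\end{proof}

The next proof examines the eigenvalues of a local graph. It is a special case of the method of the Terwilliger polynomial \cite{GK}.

\begin{theorem}
For every base vertex of $\G$, some irreducible $T$-module is not thin. Consequently no homomorphism $\Delta_q\to T$ sends $A\mapsto\cA$ and $B\mapsto\cB$.
\end{theorem}

\begin{proof}
Suppose that all the irreducible $T$-modules are thin, and write $V$ as an orthogonal direct sum of them. Exactly $109$ of the summands $W$ are nonprimary and satisfy $E^*_1W\ne0$. Consider such a summand. We have $E_0W=E^*_0W=0$. A unit vector $\xi\in E^*_1W$ is orthogonal to the all-ones vector, and it is an eigenvector for the graph induced on the neighbors of the base vertex. Let $\eta$ denote the eigenvalue. From $A^2=110I+28A+18A_2$ we get
\[
\langle A^2\xi,\xi\rangle-\eta^2=92+10\eta-\eta^2.
\]
Let $d$ denote the diameter of the Leonard system on $W$. The left side above is $0$ if $d=0$. Otherwise it is the product $b_0c_1$ for this Leonard system, whose entry $a_0$ is $\eta$. We evaluate this product using Lemma \ref{lem:LS}(ii).

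If $d=0$, then $\eta\in\{26,2,-10\}$, and none of these is a root of $92+10\eta-\eta^2$. If $d=1$, then the product is $(26-\eta)(\eta-2)$ or $(2-\eta)(\eta+10)$, which gives $\eta=8$ or $\eta=-4$. If $d=2$, then the product is $\frac12(26-\eta)(\eta+10)$. This gives $\eta^2-4\eta+76=0$, which has no real root.

So the $109$ eigenvalues $\eta$ all lie in $\{8,-4\}$. The local graph has $110$ vertices and valency $28$, so $\sum\eta=-28$ and $\sum\eta^2=110\cdot28-28^2=2296$. Therefore
\[
0=\sum(\eta-8)(\eta+4)=2296+112-32\cdot109=-1080,
\]
a contradiction. The last assertion follows from Theorem \ref{thm:iff}.
\end{proof}

%======================================================================
\begin{thebibliography}{99}\small

\bibitem{BI} E. Bannai and T. Ito, {\em Algebraic Combinatorics I: Association Schemes}, Benjamin/Cummings, Menlo Park, 1984.

\bibitem{BCN} A. E. Brouwer, A. M. Cohen and A. Neumaier, {\em Distance-Regular Graphs}, Springer, Berlin, 1989.

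\bibitem{C02} J. S. Caughman IV, The parameters of bipartite $Q$-polynomial distance-regular graphs, {\em J. Algebraic Combin.} {\bf15} (2002), 223--229.

\bibitem{C04} J. S. Caughman IV, Bipartite $Q$-polynomial distance-regular graphs, {\em Graphs Combin.} {\bf20} (2004), 47--57.

\bibitem{DKT} E. R. van Dam, J. H. Koolen and H. Tanaka, Distance-regular graphs, {\em Electron. J. Combin.} (2016), Dynamic Survey DS22.

\bibitem{Dickie} G. A. Dickie, {\em $Q$-polynomial structures for association schemes and distance-regular graphs}, Ph.D. thesis, University of Wisconsin, 1995.

\bibitem{GK} A. L. Gavrilyuk and J. H. Koolen, The Terwilliger polynomial of a $Q$-polynomial distance-regular graph and its application to pseudo-partition graphs, {\em Linear Algebra Appl.} {\bf466} (2015), 117--140.

\bibitem{LT} M. S. Lang and P. Terwilliger, Almost-bipartite distance-regular graphs with the $Q$-polynomial property, {\em European J. Combin.} {\bf28} (2007), 258--265.

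\bibitem{Leo} D. A. Leonard, Rational functions and association scheme parameters, {\em J. Algebraic Combin.} {\bf6} (1997), 269--277.

\bibitem{MK} J. Ma and J. H. Koolen, Twice $Q$-polynomial distance-regular graphs of diameter 4, arXiv:1405.2546.

\bibitem{Mik} \v{S}. Miklavi\v{c}, On bipartite $Q$-polynomial distance-regular graphs with diameter 9, 10, or 11, {\em Electron. J. Combin.} {\bf25} (2018), P1.52.

\bibitem{Soi} L. H. Soicher, Yet another distance-regular graph related to a Golay code, {\em Electron. J. Combin.} {\bf2} (1995), N1.

\bibitem{Talg} P. Terwilliger, The subconstituent algebra of an association scheme I, {\em J. Algebraic Combin.} {\bf1} (1992), 363--388.

\bibitem{Talg2} P. Terwilliger, The subconstituent algebra of an association scheme II, {\em J. Algebraic Combin.} {\bf2} (1993), 73--103.

\bibitem{T95} P. Terwilliger, A new inequality for distance-regular graphs, {\em Discrete Math.} {\bf137} (1995), 319--332.

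\bibitem{T01} P. Terwilliger, Two linear transformations each tridiagonal with respect to an eigenbasis of the other, {\em Linear Algebra Appl.} {\bf330} (2001), 149--203.

\bibitem{UAW} P. Terwilliger, The universal Askey-Wilson algebra, {\em SIGMA} {\bf7} (2011), 069.

\bibitem{T21} P. Terwilliger, Notes on the Leonard system classification, {\em Graphs Combin.} {\bf37} (2021), 1687--1748.

\bibitem{TV} P. Terwilliger and R. Vidunas, Leonard pairs and the Askey-Wilson relations, {\em J. Algebra Appl.} {\bf3} (2004), 411--426.

\bibitem{TZ} P. Terwilliger and A. \v{Z}itnik, Distance-regular graphs of $q$-Racah type and the universal Askey-Wilson algebra, {\em J. Combin. Theory Ser. A} {\bf125} (2014), 98--112; numbering as in arXiv:1307.7968.

\end{thebibliography}

\end{document}
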